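# Graphs with no $K_t$ minor are $3.62t$-choosable for large $t$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every graph with no $K_t$ minor has list chromatic number at most $\big(\frac{5+\sqrt5}{2}+o(1)\big)t$. We also prove that list chromatic number $(3+o(1))t$ forces a $t$-vertex minor with only $t^{1+o(1)}$ missing edges.

## 1. Introduction

Graphs are finite and simple, and logarithms are natural. We write $\chi$, $\chi_\ell$ and $\chi_f$ for the chromatic, list chromatic and fractional chromatic numbers, and $h(G)$ for the largest order of a complete minor of $G$. A graph is *$(\varepsilon,t)$-dense* if it has $t$ vertices and at least $(1-\varepsilon)\binom t2$ edges.

### Previous results

Nguyen [13] proved that, for $0<\varepsilon<1/256$, chromatic number $Ct\log\log(1/\varepsilon)$ forces an $(\varepsilon,t)$-dense minor. This extended the $O(t\log\log t)$ bound of Delcourt and Postle [3] for graphs with no $K_t$ minor.

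After improvements by Liu and Luo [10] and Lin [9], Norin and Steiner [15] proved that $\chi(G)=O(h(G))$, which removes the dependence on $\varepsilon$. OpenAI [17] proved that $\chi_\ell(G)=O(h(G))$; see also Gu and Xu [5].

The remaining question is the constant. The best bounds we know of are due to Postle and Wood [18]. They proved $\chi(G)\le200h(G)$ and $\chi_\ell(G)\le219h(G)$, and a later version of their preprint announces $\chi(G)\le30h(G)$. The asymptotic constant is at least $3/2$ for $\chi$, by Ryan's refinement (see [18]) of the counterexample to Hadwiger's conjecture [16]. It is at least $2$ for $\chi_\ell$, by Steiner [22].

### New results

**Theorem 1.** *For every $\eta>0$ and all sufficiently large $t$, every graph $G$ with no $K_t$ minor satisfies*
$$\chi(G)\le\chi_\ell(G)\le\Big(\frac{5+\sqrt5}{2}+\eta\Big)t .$$

**Theorem 2.** *For every $\eta>0$ there is $C$ such that, for all sufficiently large $t$, every graph $G$ with $\chi_\ell(G)\ge(3+\eta)t$ has a minor with $t$ vertices and at most $t(\log t)^C$ non-edges.*

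So, for large $t$, Nguyen's factor $C\log\log(1/\varepsilon)$ can be replaced by $3.62$ for every $\varepsilon\ge0$. It can be replaced by $3+\eta$ for $\varepsilon$ as small as $(\log t)^{O_\eta(1)}/t$. In both cases the hypothesis is needed only for $\chi_\ell$. The results are asymptotic, and we claim no improvement on [18] for small $t$.

The proofs use neither the linear Hadwiger theorem nor the Delcourt–Postle reduction. They go through the parameter
$$\psi_k(G)=k\,\mathbb E\,\chi_f(G[T]),$$
where $T$ contains each vertex independently with probability $1/k$. Note that $\psi_k(G)\le|G|$.

**Theorem 3.** *For every $\eta>0$ there is $C$ such that the following holds for all sufficiently large $t$. There are integers $k,n$ with $2\le k\le(\log t)^C$ and $t\le n\le\eta kt$ such that every graph $G$ with no $K_t$ minor satisfies*
$$\chi_\ell(G)\le(1+\eta)\Big(t+\max_{P\subseteq V(G),\ |P|\le n}\psi_k(G[P])\Big).$$

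Let $h_d(G)$ be the largest order of a minor $F$ of $G$ with at most $d|F|$ non-edges. Put $\kappa=(3+\sqrt5)/2$, so that $(\kappa-1)(\kappa-2)=1$.

**Theorem 4.** *Let $n,k\ge2$ be integers and let $d=9k^9\log^2n$. Every graph $G$ with at most $n$ vertices satisfies*

(a) $\psi_k(G)\le2h_d(G)+8n/k$;

(b) $\psi_k(G)\le\kappa\,h(G)+O(n/k+d^2k^2\sqrt n)$, *with an absolute implied constant.*

*Proof of Theorems 1 and 2.* Take $k,n$ from Theorem 3. Then $n/k\le\eta t$, and $k$, $d$ and $n/t$ are bounded by powers of $\log t$. If $G$ has no $K_t$ minor, Theorem 4(b) bounds the maximum in Theorem 3 by $\kappa t+O(\eta t)$. Since $\eta$ is arbitrary, Theorem 1 follows.

Now suppose $G$ has no $t$-vertex minor with at most $dt$ non-edges. Then $G$ has no $K_t$ minor. Also $h_d(G)<t$: by averaging, a graph with $N\ge t$ vertices and at most $dN$ non-edges has a $t$-vertex induced subgraph with at most $dt$ non-edges. Theorems 3 and 4(a) give $\chi_\ell(G)\le(1+\eta)(3+8\eta)t$, and Theorem 2 follows. ∎

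**Corollary 5.** (a) *Graphs with no odd $K_t$ minor are $(5+\sqrt5+o(1))t$-colourable.*

(b) *For fixed $r\ge3$, graphs with no $K_r$ subgraph and no $K_t$ minor are $(1+o(1))t$-choosable.*

*Proof.* Steiner [23] proved that if all graphs with no $K_t$ minor are $K$-colourable, then all graphs with no odd $K_t$ minor are $2K$-colourable. This gives (a). For (b), the usual Ramsey bound shows that $K_r$-free graphs on at most $n$ vertices have chromatic number $O_r(n^{1-1/r})$. Hence the maximum in Theorem 3 is $o(t)$. ∎

For large $M$, the graph $K_{t-2,M}$ has no $K_t$ minor and is not $(t-2)$-choosable. So Corollary 5(b) and the additive term $t$ in Theorem 3 are asymptotically best possible.

### Results used

We use the Chernoff–Hoeffding and McDiarmid inequalities, the Lovász local lemma, linear programming duality, and the five results below. Entropy, mutual information and relative entropy are denoted by $\mathsf H$, $\mathsf I$ and $\mathsf D$, and $c_0$ is an absolute constant.

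- **(RS)** Reed and Seymour [20]: $\chi_f(G)\le2h(G)$.
- **(KT)** Kostochka [7] and Thomason [24]: graphs with no $K_t$ minor have average degree $O(t\sqrt{\log t})$. We use only the bound $t\log t$, for large $t$.
- **(NP)** Norin and Postle [14, Theorem 3.2]: if $A,B$ are disjoint vertex sets in a graph with no $K_t$ minor, $t\ge3$, then
$$e(A,B)\le c_0t\sqrt{\log t}\sqrt{|A||B|}+t(|A|+|B|).$$
- **(CF)** Conroy and Filtser [2, Theorem 1]: let $H$ have no $K_t$ minor and let $r\ge c_0$. There is a random partition of $V(H)$ in which any two vertices of a part are at distance at most $r$ in $H$, and each closed neighbourhood lies within one part with probability at least $1-c_0(\log t)/r$.
- **(M)** Marton [11]: if $\nu$ is a product measure on the subsets of $V$ and $\nu'$ is any probability measure on them, there is a coupling $(S,T)$ of $\nu$ and $\nu'$ with $\mathbb E|S\triangle T|\le\sqrt{|V|\,\mathsf D(\nu'\|\nu)/2}$.

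## 2. Proof of Theorem 4

The small-graph arguments in [15, 17, 5, 18] also start from (RS). Those in [17, 5, 18] find minors in independent random subsets and join them by paths. We instead condition the random subsets so that their minors are already almost completely adjacent to one another.

### 2.1 Combining structures found in random subsets

The conditioning step below is the "pinning" method of Montanari [12] and Raghavendra and Tan [19].

Let $|V|\le n$. Let $\mathcal O$ be a finite set of *objects*, each having a nonempty *support* in $V$. Suppose $\mathcal O$ carries a symmetric reflexive relation called *compatibility*. A *packing* is a set of objects with pairwise disjoint supports.

**Lemma 6.** *Let $k\ge2$ be an integer and let $\Lambda>0$ satisfy $\Lambda\ge\log(|\mathcal O|+1)$. For each $T\subseteq V$, let $\mathcal M(T)$ be a packing of pairwise compatible objects supported in $T$. Let $\nu$ be the law of a set containing each element of $V$ independently with probability $1/k$, and put $\bar m=\mathbb E_\nu|\mathcal M(T)|$. Then there is a packing $\mathcal N$ with $|\mathcal N|\ge k\bar m-3n/k$ and at most $k^7\Lambda^2|\mathcal N|$ incompatible pairs.*

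*Proof.* We may assume $k\bar m>3n/k$. Write each $\mathcal M(T)$ as a list, padded to length $n$ with a dummy object compatible with everything. Draw $T$ from $\nu$, and let $O_1,O_2,\dots$ be the entries of its list at independent uniform positions.

Put $J=\lceil n/(k^4\Lambda)\rceil$. By the chain rule,
$$\sum_{j=0}^{J-1}\mathsf I(O_{j+1};O_{J+1}\mid O_1,\dots,O_j)\le\mathsf H(O_{J+1})\le\Lambda .$$
So for some $j<J$, the variable $Z=(O_1,\dots,O_j)$ satisfies
$$\mathsf I(O_{j+1};O_{J+1}\mid Z)\le\frac{k^4\Lambda^2}{n},\qquad \mathsf I(T;Z)\le j\Lambda\le\frac n{k^4}.\tag{1}$$

Given $Z=z$, let $\nu_z$ be the law of $T$, and let $\mu_z$ be the common law of $O_{j+1}$ and $O_{J+1}$. Let $\gamma_z$ be the probability that two independent samples from $\mu_z$ are incompatible. The objects $O_{j+1}$ and $O_{J+1}$ are always compatible. Hence their conditional joint law has relative entropy at least $-\log(1-\gamma_z)\ge\gamma_z$ with respect to $\mu_z\otimes\mu_z$. By (1),
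$$\mathbb E\gamma_Z\le k^4\Lambda^2/n.\tag{2}$$

For each $z$, fix a coupling of $\nu$ and $\nu_z$ as in (M). We have $\mathbb E\,\mathsf D(\nu_Z\|\nu)=\mathsf I(T;Z)$. By (1) and Jensen's inequality, the expected size of the symmetric difference in these couplings, averaged over $Z$, is at most $n/k^2$.

Independently of $Z$, form sets $S_1,\dots,S_k$ as follows. Each element of $V$, independently, goes into all of them with probability $k^{-2}$, into $S_i$ alone with probability $k^{-1}-k^{-2}$ for each $i$, and otherwise into none. Each $S_i$ has law $\nu$, and the sets are *pairwise* independent. Their common intersection $S_0$ has expected size at most $n/k^2$, and the sets $S_i\setminus S_0$ are disjoint.

Generate $T_i$ from $S_i$ by the coupling belonging to $Z$, using fresh randomness for each $i$. Given $Z$, the sets $T_i$ are pairwise independent with law $\nu_Z$. Unconditionally, each has law $\nu$.

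For each $i$, keep the members of $\mathcal M(T_i)$ that are supported in $S_i\setminus S_0$. The kept objects form a packing $\mathcal N$. At most $|T_i\setminus S_i|+|S_0|$ members of $\mathcal M(T_i)$ are lost, so $\mathbb E|\mathcal N|\ge k\bar m-2n/k$. By (2), the number $M$ of incompatible pairs in $\mathcal N$ satisfies
$$\mathbb EM\le\binom k2n^2\,\mathbb E\gamma_Z\le k^6\Lambda^2n.$$
Some outcome therefore has $|\mathcal N|-M/(k^7\Lambda^2)\ge k\bar m-3n/k>0$. This outcome has both required properties. ∎

*Proof of Theorem 4(a).* The objects are the nonempty connected vertex sets of size at most $k$, each being its own support. Two are compatible if they are equal or joined by an edge. Take $\Lambda=3k\log n$, so that $k^7\Lambda^2=d$.

Let $\mathcal M(T)$ consist of the branch sets of size at most $k$ in a model of a largest complete minor of $G[T]$. By (RS), $|\mathcal M(T)|\ge\chi_f(G[T])/2-|T|/k$. Contracting the sets given by Lemma 6 shows that $h_d(G)\ge\psi_k(G)/2-4n/k$. ∎

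### 2.2 Complete minors with spare vertices

To repair the missing edges we need a spare vertex for each branch set.

A *chain* is an alternating sequence $X_1,y_1,X_2,y_2,\dots$ of nonempty connected sets $X_i$ and vertices $y_i$, all disjoint, in which each $X_i$ is adjacent to every later term. It is *complete* if it is empty or ends with a term $y_j$. Let $s(G)$ be the largest number of sets $X_i$ in a complete chain. Every chain then has at most $s(G)+1$ sets.

The next argument is modelled on those of Duchet and Meyniel [4] and Reed and Seymour [20].

**Lemma 7.** $\chi_f(G)\le\kappa(s(G)+1)+2\sqrt{|G|}$.

*Proof.* Write $s=s(G)$. Let $w\ge0$ be a vertex weighting in which every independent set has weight at most $1$.

**Claim 1.** *Let $u_0\dots u_l$ be an induced path with $l\ge1$ and $w(u_0)\le w(u_l)$. It has a nonempty initial segment $P$ and an independent set $A\subseteq P\setminus\{u_0\}$ with $w(P)\le\kappa w(A)$.*

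Let $a=w(u_l)+w(u_{l-2})+\cdots$ and $b=w(u_{l-1})+w(u_{l-3})+\cdots$, summing over positive indices only. If $b\le(\kappa-2)a$, the whole path has weight at most $2a+b\le\kappa a$. Otherwise $a\le(\kappa-1)b$, and the path without $u_l$ has weight at most $a+b\le\kappa b$. This proves Claim 1.

For $C\subseteq V(G)$, let $\alpha(C)$ be the independence number of $G[C]$. Let $w^*(C)$ be the largest weight in $C$, with $w^*(\emptyset)=0$.

**Claim 2.** *Take a chain with sets $X_1,\dots,X_j$, and a vertex set $C$ disjoint from the chain. Put $\theta=0$ if the chain is complete and $\theta=1$ otherwise. There are independent sets $I_1,\dots,I_{s+1}\subseteq C$, with no edge between $I_i$ and $X_i$ for $i\le j$, such that*
$$w(C)\le\kappa\sum_i w(I_i)+\max\{\alpha(C)-1,0\}+\theta w^*(C).$$

We use induction on $|C|$ and then on $j$. The empty case is trivial. If $G[C]$ has components $C_1,\dots,C_r$ with $r\ge2$, apply induction to each and take unions. The inequality follows because $\sum_a\alpha(C_a)=\alpha(C)$ and $\sum_aw^*(C_a)\le w^*(C)+r-1$.

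Now let $G[C]$ be connected, and let $v$ be a heaviest vertex of $C$. One of the following cases applies.

1. *Some $X_i$ has no neighbour in $C$.* Delete $X_i$ and, if present, $y_i$. This does not increase $\theta$. Apply induction and reindex the independent sets; $X_i$ imposes no restriction.

2. *Some $X_i$ has a neighbour in $C$ but is not adjacent to $v$.* Take a shortest path in $G[C]$ from the neighbours of $X_i$ to $v$. Only its first vertex is adjacent to $X_i$. Take $P$ and $A$ from Claim 1. Apply induction with $X_i\cup P$ in place of $X_i$ and $C\setminus P$ in place of $C$. Then add $A$ to $I_i$, which remains independent and has no edge to the original $X_i$.

3. *Every $X_i$ is adjacent to $v$, and $\theta=1$.* Append $y_j=v$ and apply induction to $C\setminus\{v\}$. The term $\theta w^*(C)$ pays for $v$.

4. *Every $X_i$ is adjacent to $v$, and $\theta=0$.* Append $X_{j+1}=\{v\}$, apply induction to $C\setminus\{v\}$, and add $v$ to $I_{j+1}$. This suffices because $w(v)+w^*(C\setminus\{v\})\le2w(v)\le\kappa w(v)$.

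This proves Claim 2. Taking the empty chain and $C=V(G)$, linear programming duality gives $\chi_f(G)\le\kappa(s+1)+\alpha(G)$.

Finally, repeatedly remove independent sets of size greater than $\sqrt{|G|}$. There are at most $\sqrt{|G|}$ removals. Applying the last bound to the remaining induced subgraph proves the lemma. ∎

*Proof of Theorem 4(b).* The objects are triples $(X,y,i)$, where $X$ is connected, $1\le|X|\le k$, $y\in V(G)\setminus X$ and $1\le i\le n$. The support is $X\cup\{y\}$. Distinct objects $(X,y,i)$ and $(X',y',i')$ with $i\le i'$ are compatible if $i<i'$ and $X$ is adjacent to both $X'$ and $y'$. Again take $\Lambda=3k\log n$.

Let $\mathcal M(T)$ consist of the triples $(X_i,y_i,i)$ with $|X_i|\le k$ from a longest complete chain in $G[T]$. Lemmas 6 and 7 give a packing of $N\le n$ objects with at most $dN$ incompatible pairs, where
$$N\ge\psi_k(G)/\kappa-4n/k-O(k\sqrt n).$$

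Put $D=dk$. Discard the at most $2n/k$ objects that are incompatible with more than $D$ others. Sort the rest by third coordinate, and write $X_a,y_a$ for the set and vertex in position $a$. If $a<a'$ are compatible, then $X_a$ is adjacent to both $X_{a'}$ and $y_{a'}$.

Split the positions into consecutive blocks of size $\lceil\sqrt n\rceil$, discarding an incomplete final block. Map each block except the last to the next block by a uniformly random bijection. Call the resulting injection $\pi$.

Call a position $a$ in the domain of $\pi$ *bad* if $\pi(a)$ is incompatible with $a$, or with some position that is incompatible with $a$. This has probability at most $(D+D^2)/\sqrt n$. Fix $\pi$ with at most $(D+D^2)\sqrt n$ bad positions.

For the positions $a$ in the domain that are not bad, the sets $X_a\cup\{y_{\pi(a)}\}$ are disjoint and connected. They are also pairwise adjacent. Indeed, if $a'<a$, then $a'$ is compatible with $a$ or with $\pi(a)$, so $X_{a'}$ is adjacent to $X_a$ or to $y_{\pi(a)}$. Thus $h(G)\ge N-2n/k-O(D^2\sqrt n)$, as required. ∎

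## 3. Colouring a small graph

For $m\ge1$ and $x\in[0,1/m]^{V(G)}$, define
$$f(x)=f_{G,m}(x)=\frac1m\,\mathbb E\,\chi_f(G[T]),$$
where $T$ contains each $v$ independently with probability $mx_v$.

The function $f$ is multilinear. Adding a vertex increases $\chi_f$ by an amount in $[0,1]$, so
$$0\le\partial_vf\le1,\qquad|\partial_u\partial_vf|\le m.\tag{3}$$

For each $T$, take an optimal fractional colouring of $G[T]$ that covers every vertex of $T$ with weight exactly $1$. Averaging over $T$ and dividing by $m$ gives:

**(F)** There are nonnegative weights on the independent sets of $G$, with total $f(x)$, such that the sets containing $v$ have total weight exactly $x_v$.

**Lemma 8.** *Let $R\ge10$ be an integer and let $1\le m\le\tau/R^{15}$. Let $|G|\le R\tau$, and let $L$ be a list assignment with $|L(v)|\ge\tau$ for all $v$. Put $x^*_v=1/|L(v)|$. If $f_{G,m}(x^*)\le1-8/R$, then $G$ is $L$-colourable.*

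*Proof.* Reserve each colour independently with probability $2/R^2$. Since $\tau\ge R^{15}$, we have $2R\tau e^{-\tau/(6R^2)}<1$. By Chernoff's inequality we may therefore assume that each list $L(v)$ has between $|L(v)|/R^2$ and $3|L(v)|/R^2$ reserved colours.

We process the unreserved colours one at a time. Put $\sigma=\tau/R^4$, and let $\ell(v)$ be the number of unprocessed unreserved colours in $L(v)$. Define
$$x_v=\begin{cases}1/(\sigma+\ell(v))&\text{if $v$ is uncoloured},\\0&\text{otherwise},\end{cases}\qquad\Phi(x)=f(x)+\frac{\|x\|_1}{R^2}.$$
We always have $x_v\le1/\sigma\le1/m$. Initially $x\le(1+4/R^2)x^*$, and $\|x^*\|_1\le R$. So (3) gives, initially,
$$\Phi(x)\le f(x^*)+4/R+2/R\le1-2/R.$$

Suppose $\Phi(x)\le1$ when colour $c$ is reached. Let $U$ be the set of uncoloured vertices whose lists contain $c$. In (F), split each independent set $I$ into at most $1+|I|/R^2$ sets of size at most $R^2$, each keeping the weight of $I$. The total weight is now at most $\Phi(x)\le1$. Give the remaining weight to the empty set, and intersect all sets with $U$. We obtain a random independent set $I\subseteq U$ with $|I|\le R^2$ and $\Pr(v\in I)=x_v$ for every $v\in U$.

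Give colour $c$ to $I$. The new vector $x'$ is zero on $I$, equals $x_v/(1-x_v)$ on $U\setminus I$, and agrees with $x$ elsewhere. Hence $\mathbb Ex'=x$, and we can choose $I$ with $\nabla\Phi(x)\cdot(x'-x)\le0$. Taylor's theorem and (3) then give
$$\Phi(x')\le\Phi(x)+\frac m2\|x'-x\|_1^2.$$

At each step,
$$\|x'-x\|_1\le R^2/\sigma+R\tau/\sigma^2\le2R^9/\tau.$$
Over the whole process, each coordinate rises to at most $1/\sigma$ and falls at most once. So the sum of $\|x'-x\|_1$ over all steps is at most $2R\tau/\sigma=2R^5$. The total increase of $\Phi$ is therefore at most $2mR^{14}/\tau\le2/R$. Thus $\Phi\le1$ throughout, and the process runs to the end.

At the end every uncoloured vertex has $x_v=1/\sigma$. Since $\Phi\le1$, there are at most $\sigma R^2=\tau/R^2$ such vertices. Give them distinct reserved colours greedily. ∎

## 4. Decomposing minor-free graphs

For the rest of the paper, fix an integer $q\ge100$ and let $t$ be sufficiently large in terms of $q$. The notation $\tilde O(g)$ means at most $g\cdot(\log t)^c$, where $c$ depends only on $q$. Set
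$$\delta=\frac1q,\qquad Q=\lceil\log^5t\rceil,\qquad\tau=\frac{\delta t}{2qQ},\qquad\Delta=4(4\log^2t)^{q+1}\,t\log t,$$
$$\beta=\frac{6\Delta}{\delta\tau},\qquad\phi=\frac{\delta\tau}{24\beta^{3q}\Delta\log^4t}.$$
Each of $\Delta/t$, $t/\tau$ and $1/\phi$ is $\tilde O(1)$.

### 4.1 Levels

**Lemma 9.** *Every graph $G$ with no $K_t$ minor has a level function $\lambda:V(G)\to\mathbb Z_{\ge0}$ such that each vertex $v$ has*

(i) *at most $(1+\delta)t$ neighbours of level at least $\lambda(v)+2$;*

(ii) *at most $\Delta$ neighbours of level at least $\lambda(v)-q$.*

*Proof.* Let $S\subseteq V(G)$. Let $B$ be the set of vertices outside $S$ with more than $(1+\delta)t$ neighbours in $S$. By (NP),
$$\delta|B|\le c_0\sqrt{\log t}\sqrt{|B||S|}+|S|,$$
so $|B|=O(q^2\log t)\,|S|$. Put $b=4\log^2t$. It follows that at most $b|S|/4$ vertices of $G$ have more than $(1+\delta)t$ neighbours in $S$.

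Start with $\lambda\equiv0$. While some vertex violates (i) or (ii), raise its level by one. Put $V_i=\{v:\lambda(v)\ge i\}$ for $i\in\mathbb Z$; these sets only grow.

Let $i\ge1$. Each vertex of $V_i$ was once raised from level $i-1$. So it has more than $(1+\delta)t$ neighbours in $V_{i+1}$, or more than $\Delta$ neighbours in $V_{i-1-q}$. Apply the first paragraph to $V_{i+1}$ and (KT) to $G[V_{i-1-q}]$. At all times,
$$|V_i|\le\frac b4|V_{i+1}|+\frac{1}{4b^{q+1}}|V_{i-1-q}|.$$
Hence the finite sum $\Sigma=\sum_{i\ge1}b^i|V_i|$ satisfies $\Sigma\le\Sigma/4+(\Sigma+2|G|)/4$, that is, $\Sigma\le|G|$. Every raise increases $\Sigma$ by at least one, so the process stops. ∎

### 4.2 Small pieces

Call a graph *moderate* if it has no $K_t$ minor, maximum degree at most $\Delta$, and at most $\exp(\log^4t)$ vertices.

The next lemma is a variant of a theorem of Krivelevich and Nenadov [8]. We prove it because we need polynomial dependence on the expansion.

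**Lemma 10.** *Let $F$ be a moderate graph on $N$ vertices. Suppose $e(S,V(F)\setminus S)\ge\phi\Delta|S|$ whenever $|S|\le N/2$. Then $N=\tilde O(t)$.*

*Proof.* Assume $N\ge t$. The minimum degree is at least $\phi\Delta$. Every set $S$ with $|S|\le N/2$ has at least $\phi|S|$ neighbours outside $S$. Put $\rho=7\phi^{-1}\log N$ and $p=\phi^3/(2000\rho)$, so that $1/p=\tilde O(1)$.

**Claim.** *If $|X|\le\phi N/8$, there is $B\supseteq X$ with $|B|\le3|X|/\phi$ such that any two vertices outside $B$ are joined in $F-X$ by a path with at most $\rho$ vertices.*

Call $S\subseteq V(F)\setminus X$ *poor* if $|S|\le N/2$ and $S$ has at most $\phi|S|/2$ outside neighbours in $F-X$. Every poor set has size at most $2|X|/\phi\le N/4$. Take a largest poor set $S$, possibly empty, and put $B=X\cup S$.

A nonempty set $U$ disjoint from $B$ with $|U|\le N/4$ has more than $\phi|U|/2$ outside neighbours in $F-B$, since otherwise $S\cup U$ would be poor. Starting from a vertex outside $B$, repeatedly add all neighbours in $F-B$ until the size exceeds $N/4$. Then continue in $F-X$ until it exceeds $N/2$. Each step multiplies the size by at least $1+\phi/2\ge e^{\phi/3}$, so there are at most $3\phi^{-1}\log N$ steps. Any two of the resulting sets meet, which proves the claim.

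Choose $Y$ by including each vertex independently with probability $p$. By Chernoff's inequality we may assume that $pN/2\le|Y|\le2pN$, and that every vertex of $F$ has between $p\phi\Delta/2$ and $2p\Delta$ neighbours in $Y$. The number $E$ of edges of $F[Y]$ then satisfies
$$E\ge p^2\phi\Delta N/8.\tag{4}$$

Label the vertices of $Y$ independently and uniformly with $a=\lceil4\sqrt E+16\Delta\rceil$ labels. Call an edge of $F[Y]$ *good* if its ends have different labels and no other edge of $F[Y]$ has the same unordered pair of labels. An edge fails to be good with probability at most $(1+2\Delta)/a+2E/a^2<1/2$. Fix a labelling with at least $E/2$ good edges.

Take a maximal family of internally disjoint paths with these properties:

- each path joins two equally labelled vertices of $Y$;
- each path has at most $\rho$ internal vertices, none of them in $Y$;
- the pairs of ends form a forest on $Y$.

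Let $X$ consist of $Y$ and the vertices of these paths. Then $|X|\le4\rho pN\le\phi N/8$. Take $B$ from the claim, and call $y\in Y$ *lost* if all its neighbours lie in $B$.

Counting adjacencies between $B$ and $Y$ shows that at most $2p|B|/\phi\le24\rho p^2N/\phi^2$ vertices are lost. They meet at most $48\rho p^3\Delta N/\phi^2\le E/4$ edges of $F[Y]$.

By maximality and the claim, equally labelled vertices that are not lost lie in the same tree of the forest. For each label, contract this tree together with its paths. The good edges give a minor with at most $a$ vertices and at least $E/4$ edges. By (KT), $E/4\le at\log t$, and hence $E=\tilde O(t^2)$. Now (4) gives $N=\tilde O(t)$. ∎

Fix an integer $n=\tilde O(t)$, with $n\ge t$, that bounds $N$ in Lemma 10.

A *layout* in a graph is a sequence of disjoint vertex sets, called *pieces*, each of size at most $n$, such that each vertex of a piece has at most $\tau$ neighbours in earlier pieces. A layout need not cover every vertex.

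**Lemma 11.** *Every moderate graph $F$ has a random layout that covers each vertex with probability at least $1-\delta$.*

*Proof.* By the minimax theorem and continuity, it suffices to find, for each positive vertex weighting $w$ of total weight $1$, a layout covering weight at least $1-\delta$. We group the weights by scale, as in [21].

Delete the lightest class of vertices according to the residue of $\lfloor\log_\beta w(v)\rfloor$ modulo $3q$. This loses weight at most $\delta/3$. The remaining vertices fall into *blocks*, one for each run of consecutive undeleted values. Weights in one block differ by a factor at most $\beta^{3q}$. Weights in different blocks differ by a factor at least $\beta$.

Mark each vertex with more than $\tau/2$ neighbours in heavier blocks. By double counting, the marked weight is at most $2\Delta/(\beta\tau)=\delta/3$.

Partition each block $W$ as follows, starting with the single part $W$. While some part $A$ has a subset $S$ with $|S|\le|A|/2$ and $e(S,A\setminus S)<\phi\Delta|S|$, split $A$ into $S$ and $A\setminus S$. By Lemma 10, the final parts have size at most $n$.

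A vertex lies on the side $S$ at most $2\log^4t$ times. So at most $2\phi\Delta|W|\log^4t$ edges join different parts of $W$. Mark each vertex incident with more than $\tau/2$ of these edges. By the choice of $\phi$, this marks at most $\delta\beta^{-3q}|W|/3$ vertices of $W$, of total weight at most $\delta w(W)/3$.

Remove all marked vertices and list the parts, with heavier blocks first. This is the required layout. ∎

## 5. Proof of Theorem 3

Put $R=\lceil n/\tau\rceil$ and $k=2R^{16}$. Then $R\ge8q$, $k=\tilde O(1)$ and $n\le\delta kt$. Let $G$ have no $K_t$ minor, and define
$$u=\max\Big\{\delta t,\ \max_{|P|\le n}\psi_k(G[P])\Big\},\qquad K_0=\frac u{1-2\delta},\qquad K=\Big\lceil\frac{K_0+(1+2\delta)t}{1-6\delta}\Big\rceil .$$
Let $L$ assign a list of $K$ colours to each vertex. We show that $G$ is $L$-colourable. Taking $q$ large in terms of $\eta$ then proves the theorem.

Put $m=K_0/k$. Since $\delta t\le K_0\le2n$, we have $1\le m\le\tau/R^{15}$, as Lemma 8 requires.

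Take $\lambda$ from Lemma 9. Let $H$ be the spanning subgraph of $G$ consisting of the edges whose ends differ in level by at most $q$. By Lemma 9(ii), $H$ has maximum degree at most $\Delta$.

### Step 1. A local random clustering

Apply (CF) to $H$ with $r=\log^2t$. For a vertex set $C$, let $\pi_C$ be the probability that $C$ is a part. Call $C$ a *cluster* if $\pi_C>0$. Balls of radius $r$ in $H$ have at most $\exp(\log^4t)$ vertices, so $H[C]$ is moderate for every cluster $C$.

We use correlated sampling, as in [6]. Give each cluster $C$ an independent exponential clock of rate $\pi_C$. Let $C(v)$ be the cluster containing $v$ whose clock is smallest. Since $\sum_{C\ni v}\pi_C=1$, we have $\Pr(C(v)=C)=\pi_C$ whenever $v\in C$.

Call $v$ *safe* if $N_H[v]\subseteq C(v)$. By (CF), each vertex is safe with probability at least $1-\delta$. If $v,v'$ are safe and adjacent in $H$, then $C(v)$ and $C(v')$ both contain $v$ and $v'$. Hence $C(v)=C(v')$.

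We will take independent copies of this experiment and attach independent random marks to the clusters. Suppose each vertex $v$ has a bad event of probability at most $\exp(-2\log^4t)$, determined by the clocks and marks of the clusters containing $v$. Vertices at distance greater than $r$ use disjoint sets of variables. So the local lemma lets us avoid all the bad events.

### Step 2. Groups, tiles and sublists

Take $Q$ copies of the experiment. In each copy, mark every cluster $C$ with a random layout of $H[C]$ from Lemma 11. Restrict this layout to the safe vertices $v$ with $C(v)=C$, and concatenate over all $C$. No edge of $H$ joins the restrictions for different clusters, so the result is a layout of $H$. It covers each vertex with probability at least $1-2\delta$.

A given vertex is covered in fewer than $(1-3\delta)Q$ copies with probability at most $e^{-2\delta^2Q}$. By Step 1, we can fix $Q$ layouts of $H$ such that every vertex is covered by at least $(1-3\delta)Q$ of them.

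We next cut these layouts along the levels, using Baker's shifting method [1]. A *group* is a pair $g=(j,a)$ with $1\le j\le Q$ and $a\in\mathbb Z/q\mathbb Z$. The *tiles* of $g$ are the nonempty sets
$$A\cap\{v:i\le\lambda(v)\le i+q-2\},$$
where $A$ is a piece of layout $j$ and $i$ is an integer with $i\equiv a\pmod q$. We call $i$ the *base* of the tile. The tiles of one group are disjoint. Tiles of different groups are regarded as distinct.

A vertex is *eligible* for $g$ if it lies in a tile of $g$. Each vertex is eligible for at least a fraction $(1-3\delta)(1-\delta)\ge1-4\delta$ of the $qQ$ groups.

Now take a fresh copy of the experiment for each colour $c$, and mark each cluster with a uniformly random group. If $v$ is eligible for $g$, let $L_g(v)$ consist of the colours $c\in L(v)$ such that, in copy $c$, the vertex $v$ is safe and $C(v)$ has mark $g$. Otherwise let $L_g(v)=\emptyset$.

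For fixed $v$, the lists $L_g(v)$ are disjoint. Each colour of $L(v)$ independently belongs to one of them with probability at least $1-5\delta$. By Hoeffding's inequality and Step 1, we can fix an outcome with
$$\sum_g|L_g(v)|\ge(1-6\delta)K\quad\text{for every }v.\tag{5}$$
Adjacent safe vertices choose the same cluster, so
$$L_g(v)\cap L_{g'}(v')=\emptyset\quad\text{whenever }vv'\in E(H)\text{ and }g\ne g'.\tag{6}$$

### Step 3. The colouring

We perform rounds $i=\max\lambda,\ \max\lambda-1,\dots,2-q$. In round $i$, we first assign each vertex of level $i$ to a group for which it is eligible. Then, in each tile with base $i$, we colour the vertices assigned to that tile's group.

So at the start of round $i$, every vertex of level greater than $i$ has been assigned, and every vertex of level greater than $i+q-2$ has been coloured.

**Assigning level $i$.** Let $\lambda(v)=i$. Obtain $L'_g(v)$ from $L_g(v)$ by deleting the colours of the neighbours of $v$ of level greater than $i+q$. Let $b_g(v)$ count the neighbours of $v$ that are assigned to $g$ and have level in $[i+2,i+q]$. Put
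$$a_g(v)=|L'_g(v)|-b_g(v)-\tau$$
if this quantity is at least $\tau$, and put $a_g(v)=0$ otherwise. By (5), Lemma 9(i) and the disjointness of the lists $L_g(v)$,
$$a(v):=\sum_ga_g(v)\ge(1-6\delta)K-(1+\delta)t-2qQ\tau\ge K_0.$$
Assign $v$ to $g$ with probability $a_g(v)/a(v)$, independently for the vertices of level $i$.

For each tile $P$, with group $g$, track the vector $x^P\in[0,1/\tau]^P$ defined by
$$x^P_v=\begin{cases}1/K_0&\text{if $v$ is not yet assigned},\\1/a_g(v)&\text{if $v$ is assigned to $g$},\\0&\text{if $v$ is assigned to another group}.\end{cases}$$
Write $f_P=f_{G[P],m}$. Before the first round,
$$f_P(x^P)=\psi_k(G[P])/K_0\le1-2\delta.$$

When $v$ is assigned, the expected new value of $x^P_v$ is at most $1/a(v)\le1/K_0$. The function $f_P$ is multilinear and nondecreasing. So the expected value of $f_P(x^P)$ after assigning level $i$ is at most its value before.

By (3), the choice at one vertex affects $f_P(x^P)$ by at most $1/\tau$. McDiarmid's inequality shows that $f_P(x^P)$ increases by more than $\delta^2$ with probability at most
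$$\exp(-2\delta^4\tau^2/n)\le e^{-\sqrt t}.$$
Each tile meets at most $qQn=\tilde O(t)$ tiles. By the local lemma, we can fix the assignment of level $i$ so that no such increase occurs for any tile.

A tile meets fewer than $q$ levels. Therefore, throughout the process,
$$f_P(x^P)\le1-2\delta+q\delta^2=1-\delta\le1-8/R.\tag{7}$$

**Colouring the tiles with base $i$.** For each group $g$, process its tiles with base $i$ in the order of its layout. Let $P$ be the current tile. All its vertices have been assigned; let $P^*$ be the set of those assigned to $g$.

For $v\in P^*$, delete from $L'_g(v)$ the colours of the already coloured $H$-neighbours of $v$ that are assigned to $g$. These neighbours are of two kinds.

- Some lie in tiles with base $i$ that come from earlier pieces. There are at most $\tau$ of these.
- The others lie in tiles with base at least $i+q$. Their levels are between $\lambda(v)+2$ and $\lambda(v)+q$, so there are at most $b_g(v)$ of these.

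Thus $v$ retains at least $a_g(v)\ge\tau$ colours. We have $|P^*|\le R\tau$, and $x^P$ vanishes outside $P^*$. By (7) and monotonicity, Lemma 8 properly colours $G[P^*]$ from the remaining lists.

**The colouring is proper.** After the last round, every vertex has a colour from its list. Consider an edge of $G$.

- If it is not in $H$, its lower end avoided the colour of its higher end, by the definition of $L'_g$.
- If it is in $H$ and its ends are assigned to different groups, their colours differ by (6).
- If it is in $H$ and its ends are assigned to the same group, then either both were coloured in one application of Lemma 8, or the later end avoided the colour of the earlier one.

Hence $G$ is $L$-colourable. This proves Theorem 3, and with it Theorems 1 and 2. ∎
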